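# Exact local optimization in smoothed polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Finding a local minimizer of a quadratic program is NP-hard, and finding a local optimum of many weighted combinatorial problems is PLS-complete. We show that every local search problem whose objective is linear in its weights, with polynomially bounded integer coefficients, can be solved *exactly* in polynomial time after a small Gaussian or uniform perturbation of the weights. The feasible set and the neighborhood are arbitrary. This covers local Max-Cut on all graphs, pure Nash equilibria of congestion games and network coordination games, and concave quadratic programs over 0/1 polytopes.

For indefinite quadratic programs over well-conditioned simple polytopes, which include the hard instances of Ahmadi and Zhang, we find an exact local minimizer in smoothed quasi-polynomial time. We also prove that the FLIP algorithm for Max-Cut has polynomial smoothed complexity on every graph under the first-improvement, least-index and random pivot rules. For arbitrary pivot rules we improve the bound from $n^{O(\sqrt{\log n})}$ to $n^{O(\log\log n)}$.

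## 1. Introduction

Is it easier to find a local optimum than a global one? Johnson, Papadimitriou and Yannakakis [14] asked this for combinatorial problems, and Pardalos and Vavasis [18] asked it for quadratic programs.

The worst-case answers are discouraging. Ahmadi and Zhang [1] proved that finding a local minimizer of a quadratic function over a simplex is NP-hard. Finding even a KKT point over a box is CLS-complete [11]. Local Max-Cut, which asks for a local optimum of a quadratic function on the vertices of a cube, is PLS-complete [20].

Yet local optima are found easily in practice. Smoothed analysis [22] tests whether the hardness is fragile: an adversary chooses the instance, its weights are randomly perturbed, and the perturbed instance must be solved exactly. Throughout, $\phi$ is an upper bound on the density of each perturbed weight.

### 1.1 Previous results

- **Local Max-Cut.** On arbitrary graphs, Etscheid and Röglin [10] bounded the smoothed running time of FLIP by $\phi n^{O(\log n)}$. The best bound, $\phi n^{O(\sqrt{\log n})}$, is due to Chen, Guo, Vlatakis-Gkaragkounis, Yannakakis and Zhang [6]. Polynomial bounds are known for complete graphs [2, 4], logarithmic degree [9], and arboricity $O(\log^{1-\delta}n)$ [21]. To our knowledge, no algorithm of any kind was known to be smoothed polynomial on all graphs.
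- **Larger neighborhoods.** Moving two vertices at a time has a quasi-polynomial bound on complete graphs [7]. With three vertices, local search can take $2^{\Omega(\sqrt n)}$ steps even after perturbation [16].
- **Potential games.** For exact pure equilibria of network coordination games and congestion games, polynomial bounds are known under structural restrictions [5, 13]. For general congestion games, approximate equilibria can be found in smoothed polynomial time [12].
- **General problems.** Approximate local optima of linear objectives can be found in polynomial time [17]. For *global* optima, Beier and Vöcking [3] pass from approximate to exact solutions by showing that perturbation isolates the optimum. That argument does not apply to local optima, since there may be exponentially many approximate ones that are not exact.

We know of no previous smoothed bound for exact local minimizers of general indefinite quadratic programs.

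### 1.2 The main theorem

Norms are Euclidean unless marked otherwise. A *linear local search problem* consists of the following.

- A set of at most $2^N$ solutions, one of which is given.
- An objective $F(x,w)=f(x)+w\cdot a(x)$ to be maximized, where $w\in\mathbb R^m$ and $a(x)\in\mathbb Z^m$. We assume $\|a(x)\|\le M$ and $|f(x)|\le M$, with $M\ge1$. The term $f(x)$ depends only on $a(x)$, and is usually zero.
- A deterministic oracle that, given $(x,w)$, either *accepts* or returns $z$ with $F(z,w)>F(x,w)$.

We call $x$ a *local optimum* for $w$ if the oracle accepts, and write $C_x$ for the set of such $w$. If the oracle searches a neighborhood that does not depend on $w$, then $C_x$ is a polyhedron.

A random vector $w$ is *$\phi$-unimodal*, for $\phi\ge1$, if its coordinates are independent and each has a unimodal density bounded by $\phi$, a mode in $[-1,1]$, and second moment at most $2$. The main examples are:

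- arbitrary weights in $[-1,1]$ plus Gaussian noise of standard deviation $1/\phi$;
- weights uniform on arbitrary subintervals of $[-1,1]$ of length $1/\phi$.

Our algorithms see $w$ and $\phi$, but not the distribution of $w$. They use real arithmetic and Gaussian samples. Evaluating $a$ or $f$ counts as an oracle call. Probabilities are over $w$ and the algorithm's own randomness.

**Theorem 1.** *Let $w$ be $\phi$-unimodal.*

*(a) For every linear local search problem and every $\delta\in(0,1)$, an algorithm making $O(M^2m^4\phi^2/\delta^2)$ oracle calls and polynomially many other operations finds an exact local optimum for $w$ with probability at least $1-\delta$.*

*(b) If every $C_x$ is convex, there is an algorithm that always finds an exact local optimum for $w$. Its expected number of oracle calls and other operations is polynomial in $m,M,N,\phi$.*

Part (b) gives expected smoothed polynomial time for the following problems.

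- Local Max-Cut and Max-$k$-Cut on arbitrary graphs, graph bisection, weighted Max-SAT and Max-CSP, and the traveling salesman problem, each with any weight-independent neighborhood that can be searched in polynomial time. Up to sign, $a(x)$ is the incidence vector of the cut edges, satisfied constraints or tour edges.
- Pure Nash equilibria of network coordination games, with any graph and any number of strategies. Here $a(x)$ indicates which payoff entries are played.
- Pure Nash equilibria of explicitly given congestion games. Let $w_{r,j}$ be the cost of resource $r$ at load $j$. Put $a_{r,j}(x)=-1$ if the load of $r$ is at least $j$, and $0$ otherwise. Then $F$ is minus Rosenthal's potential.

Part (a) also covers weight-dependent neighborhoods such as Kernighan–Lin. It covers network congestion games with nonnegative costs as well: the oracle computes shortest paths, and simply accepts when some cost is negative.

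### 1.3 Quadratic programs

Let $q(x,c)=\frac12x^TQx+c\cdot x$ with $Q$ symmetric. We perturb only $c$, which is $\phi$-unimodal.

**Corollary 2.** *Let $|Q_{ij}|\le1$. Suppose that either*

- *$Q\preceq0$ and $P$ is a polytope with vertices in $\{-K,\dots,K\}^n$, or*
- *$Q_{ii}\le0$ for all $i$, and $P=[0,1]^n$ (so $K=1$).*

*Then a strict local minimizer of $q(\cdot,c)$ over $P$ can be found by solving an expected $\mathrm{poly}(n,K,\phi)$ linear programs over $P$.*

*Proof.* Take the vertices as solutions, with $a(x)=-x$ and $f(x)=-\frac12x^TQx$. Accept $x$ if $(Qx+c)\cdot(z-x)\ge0$ for all vertices $z$. This is a convex condition on $c$. If it fails, return a violating vertex, choosing an adjacent one in the second case. This vertex is strictly better, because $q$ is concave along the segment to it.

Apply Theorem 1(b). Almost surely none of these inequalities with $z\neq x$ is tight, so an accepted vertex is a strict local minimizer. ∎

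For arbitrary $Q$, let $P=\{x:Ax\le b\}$ be a polytope whose rows $A_i$ are unit vectors. Call $P$ *$\gamma$-simple* if, at each $x\in P$, the rows with slack at most $\gamma$ are linearly independent and form a matrix with least singular value at least $\gamma$.

The cube is $\frac13$-simple. The simplex $\{x\ge0,\ \sum x_i\le1\}$ is $\frac1{3n}$-simple, and up to scaling it is the feasible set of the hard instances in [1].

**Theorem 3.** *Let $P\subset\mathbb R^n$ be $\gamma$-simple, with one of its points given. Let $U\ge2$ bound $n$, the number of constraints, $\max_{x\in P}\|x\|$, $\|Q\|$, $1/\gamma$, $\phi$ and $1/\delta$. With probability at least $1-\delta$, one can find in $U^{O(\log n)}$ operations a strict local minimizer of $q(\cdot,c)$ over $P$, certified by the second-order sufficient conditions.*

### 1.4 The FLIP algorithm

The algorithm of Theorem 1 is not ordinary local search. By [16], the theorem is false for ordinary local search with an arbitrary pivot rule. For Max-Cut with single flips, we can also analyze the ordinary algorithm.

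Let $G=(V,E)$ be any graph on $n\ge2$ vertices. Its edge weights are independent, with densities on $[-1,1]$ bounded by $\phi$. Unimodality is not assumed here. FLIP starts from any cut, possibly depending on $w$, and moves one vertex at a time as long as this increases the cut weight.

A *priority rule* flips, at step $t$, the first improving vertex in some linear order. The relative order of $u$ and $v$ may depend only on:

- $u$, $v$ and $t$;
- the last steps at which $u$ and $v$ were flipped;
- the vertex flipped at step $t-1$;
- a random seed independent of $w$.

Examples are least index, cyclic first improvement, least or most recently flipped, and a uniformly random improving vertex.

**Theorem 4.** *Under any priority rule, FLIP takes $\phi n^{O(1)}$ steps in expectation.*

**Theorem 5.** *The expected length of the longest improving sequence of flips is at most $\phi n^{O(\log\log n)}$.*

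We do not obtain a polynomial bound for every pivot rule; in particular, steepest ascent is covered only by Theorem 5. We also leave open whether Theorem 3 can be made polynomial and whether Theorem 1 needs unimodality.

## 2. Proof of Theorem 1

We let the weights follow a random walk with $\tau$ steps of size $\Delta$, and make at most one local move per step. Whenever the current solution is not locally optimal, however small its improvement, the next step of the walk offers an expected gain of order $\Delta$. So the solution fails to be locally optimal at only about $1/\Delta$ times.

Meanwhile the walk travels only about $\Delta\sqrt\tau$. It can therefore run for about $1/\Delta^2$ steps while remaining hidden in the perturbation, and we arrange that it passes through the true weights at a random time. The first estimate is related to the fact that the leader among random walks changes rarely, which Devroye, Lugosi and Neu [8] used in online learning.

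### 2.1 Following a random walk

For a positive integer $\tau$, put
$$\kappa=\frac1{2\phi m},\qquad \rho=\frac{\kappa}{\sqrt{2m}},\qquad \Delta=\frac{\rho}{\sqrt\tau}.$$
Let $g_1,\dots,g_\tau$ be independent standard Gaussian vectors in $\mathbb R^m$, and let $\xi_t=\Delta(g_1+\dots+g_t)$. For an *anchor* $y\in\mathbb R^m$, put $W_t=y+\xi_t$.

Start from the given solution $x_0$. For $t=0,\dots,\tau-1$, call the oracle on $(x_t,W_t)$.

- If it accepts, set $x_{t+1}=x_t$.
- Otherwise it returns some $z_t$, and we call $t$ *active*. Let $x_{t+1}$ be the better of $x_t$ and $z_t$ under the next weights $W_{t+1}$.

**Lemma 6.** *For every fixed $y$, the expected number of active times is at most $9M(1+\|y\|)/\Delta$.*

*Proof.* Put
$$G_t=F(x_{t+1},W_{t+1})-F(x_t,W_{t+1})\ge0,\qquad Z=\Delta\sum_t g_{t+1}\cdot a(x_t).$$
Telescoping gives
$$\sum_tG_t=F(x_\tau,W_\tau)-F(x_0,y)-Z\le 2M(1+\|y\|)+M\|\xi_\tau\|-Z.\tag{1}$$
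Since $g_{t+1}$ is independent of $x_t$, we have $\mathbb EZ=0$. Also $\mathbb E\|\xi_\tau\|\le\rho\sqrt m\le1$. Hence $\mathbb E\sum_t G_t\le3M(1+\|y\|)$.

If $t$ is active, then $F(z_t,W_t)>F(x_t,W_t)$. So $a(z_t)-a(x_t)$ is a nonzero integer vector, and has norm at least $1$. Let $u_t$ be the unit vector in its direction. Then
$$G_t\ge\Delta\,(g_{t+1}\cdot u_t)^+.\tag{2}$$
Given the past, the right side has mean $\Delta/\sqrt{2\pi}\ge\Delta/3$. The lemma follows. ∎

### 2.2 Passing through the input

Given $w$, the algorithm draws $T$ uniformly from $\{0,\dots,\tau-1\}$ and draws $g=(g_1,\dots,g_\tau)$. It repeats both draws until $\|\xi_T\|\le\kappa$. Each attempt succeeds with probability at least $1/2$, because $\mathbb E\|\xi_T\|^2\le\kappa^2/2$.

It then sets $y=w-\xi_T$, so that $W_T=w$. It runs the process of §2.1 and returns $x_T$.

Write $\mathbb P_y$ for the law in which $y$ is fixed and $T,g$ are independent and unconditioned.

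**Lemma 7.** *Let $\mathcal E$ be an event determined by $(y,T,g)$. Suppose $\mathbb P_y(\mathcal E)\le\eta(1+\|y\|)$ for all $y$. Then, in the algorithm,*
$$\mathbb P(\mathcal E)=O(\eta\sqrt m),\qquad \mathbb E\big[(1+\|w\|)1_{\mathcal E}\big]=O(\eta m).$$

*Proof.* Let $p_i$ be the density of $w_i$, with mode $\mu_i$. Define
$$p_i^*(s)=\begin{cases}p_i(s+\kappa)&\text{if }s<\mu_i-\kappa,\\ \phi&\text{if }|s-\mu_i|\le\kappa,\\ p_i(s-\kappa)&\text{if }s>\mu_i+\kappa.\end{cases}$$
By unimodality, $p_i(s+h)\le p_i^*(s)$ whenever $|h|\le\kappa$. Moreover,
$$\int p_i^*=1+\frac1m,\qquad \int s^2p_i^*(s)\,ds\le(\sqrt2+\kappa)^2+(1+\kappa)^2\le6.$$
So $p^*=\prod_i p_i^*$ satisfies $\int p^*\le e$ and $\int\|y\|^2p^*(y)\,dy\le6em$.

Given any $(T,g)$ with $\|\xi_T\|\le\kappa$, the anchor $y=w-\xi_T$ has density at most $p^*$. Removing the conditioning on $(T,g)$ costs a factor of at most $2$. Thus, for every function $\psi\ge0$,
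$$\mathbb E[\psi(y)1_{\mathcal E}]\le2\int p^*(y)\,\psi(y)\,\mathbb P_y(\mathcal E)\,dy.$$
For the first claim, take $\psi=1$ and apply Cauchy–Schwarz. For the second, take $\psi(y)=2+\|y\|\ge1+\|w\|$. ∎

**Proof of Theorem 1(a).** The algorithm fails exactly when $T$ is active. By Lemma 6,
$$\mathbb P_y(T\text{ is active})\le\frac{9M(1+\|y\|)}{\Delta\tau}=\frac{9M(1+\|y\|)}{\rho\sqrt\tau}.\tag{3}$$
By Lemma 7, the failure probability is $O(Mm^2\phi/\sqrt\tau)$. This is at most $\delta$ for a suitable $\tau=O(M^2m^4\phi^2/\delta^2)$. ∎

Part (a) also works with uniform $g_t\in\{\pm1\}^m$, using Khintchine's inequality in (2). Taking $\Delta$ to be a power of two, the algorithm then only adds short dyadic numbers to the input weights.

### 2.3 Expected polynomial time

Spending time $\tau$ for failure probability of order $\tau^{-1/2}$ does not bound the expected time. We use convexity to skip the idle parts of the walk, which reduces the time to about $\sqrt\tau$.

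In *stage $k$*, put $\tau=4^k$, $H=4m^2k$ and $R_\ell=H\Delta\sqrt\ell$.

- The path is *regular* if $\|\xi_t-\xi_s\|_1\le R_{t-s}$ for all $s<t$.
- A dyadic interval $[s,s+\ell)\subseteq[0,\tau)$ is *critical* if one of the $2m$ points $W_s\pm R_\ell e_i$ lies outside $C_{x_s}$.

On a regular path, a noncritical interval contains no active time. Indeed, its weights all lie in the convex hull of those $2m$ points, and hence in $C_{x_s}$.

We process $[0,\tau)$ recursively, omitting intervals that start at or after $T$. On an interval of length one, perform the step. On a longer interval, test whether it is critical. If it is not, keep the current solution. If it is, process its two halves in order. On a regular path this computes $x_T$ correctly.

The walk is generated lazily. Sample $(T,\xi_T)$ first. Sample any other $\xi_t$ when it is needed, from its Gaussian law conditional on the nearest previously sampled times. Each processed interval then costs $\mathrm{poly}(m,k)$.

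**Lemma 8.** *With $\mathbb P_y$-probability $1-O(4^{-k})$, the path is regular and there are at most $\mathrm{poly}(m,M,\phi,k)\,2^k(1+\|y\|)$ critical intervals.*

*Proof.* We use the following form of the Chernoff bound.

> $(*)$ Suppose trials are made one after another, and each succeeds with conditional probability at least $1/7$. The probability that at least $14J$ trials are made and fewer than $J$ succeed is at most $e^{-J/4}$.

Note that a standard Gaussian exceeds $1$ with probability greater than $1/7$.

*Active times.* The path is irregular with probability at most $2m\tau^2e^{-(H/m)^2/2}\le4^{-k}$. The martingale $Z$ in (1) has conditionally Gaussian increments of variance at most $M^2\Delta^2$, so
$$\mathbb P_y(Z<-MH)\le e^{-H^2/(2\rho^2)}\le4^{-k}.$$
Outside these two events, (1) gives $\sum_tG_t<J\Delta$, where
$$J=\lceil5MH(1+\|y\|)/\Delta\rceil.$$
By (2), each active time has $G_t\ge\Delta$ with conditional probability at least $1/7$. By $(*)$, there are fewer than $14J$ active times, except with additional probability $e^{-J/4}$.

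*Critical intervals.* Suppose $[s,s+\ell)$ is critical, which is known at time $s$. Separating a rejected point from the convex set $C_{x_s}$ gives a unit vector $u$ such that
$$u\cdot(w'-W_s)\le R_\ell\quad\text{for all }w'\in C_{x_s}.$$
Put $s'=s+H^2\ell$, and suppose $s'<\tau$. The increment $u\cdot(W_{s'}-W_s)$ is a centered Gaussian of standard deviation $R_\ell$. So with conditional probability at least $1/7$ we have $W_{s'}\notin C_{x_s}$. In that case some time in $[s,s']$ is active.

Group the dyadic intervals by their length $\ell$ and by $s/\ell$ modulo $H^2+1$. Discard the last interval of each group. For the remaining intervals of a group, the windows $[s,s']$ are disjoint and end before $\tau$.

Apply $(*)$ with $14J$ in place of $J$. The probability that a given group retains $196J$ or more critical intervals, while there are fewer than $14J$ active times, is at most $e^{-J/4}$.

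There are at most $(2k+1)(H^2+1)$ groups, and $J\ge5H2^k$. So all the exceptional probabilities sum to $O(4^{-k})$. Outside the exceptional events there are $O(kH^2J)$ critical intervals. ∎

**Proof of Theorem 1(b).** Let $\mathcal B_k$ be the event that the conclusion of Lemma 8 fails. Stage $k$ costs at most
$$\mathrm{poly}(m,M,\phi,k)\,\big(2^k(1+\|w\|)+4^k1_{\mathcal B_k}\big),$$
apart from drawing $(T,\xi_T)$, which takes at most two attempts in expectation. By Lemma 7, $\mathbb P(\mathcal B_k)=O(\sqrt m\,4^{-k})$.

The stage fails only if $\mathcal B_k$ occurs or $T$ is active. By (3) and Lemma 7,
$$\mathbb E\big[(1+\|w\|)1_{\text{stage }k\text{ fails}}\big]\le\mathrm{poly}(m,M,\phi)\,2^{-k}.$$

Run stages $1,\dots,N$ with fresh randomness, and stop as soon as the oracle accepts the output at $w$. Stage $k+1$ runs only if stage $k$ fails, so each stage contributes polynomial expected cost.

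If all stages fail, run ordinary local search. This takes at most $2^N$ steps and happens with probability at most $\mathrm{poly}(m,M,\phi)2^{-N}$. ∎

## 3. Indefinite quadratic programs: proof of Theorem 3

In a continuous problem, improving moves can be arbitrarily short, so (2) fails. The random walk still shows that the solution is stable at every scale. We use this to halve the number of nearly degenerate constraints from each scale to the next.

### 3.1 Preliminaries

For $x\in P$, let $I=I(x)$ be the set of tight constraints. Call $x$ *settled* for $c$ if $Q$ is positive definite on $\ker A_I$ and
$$Qx+c+A_I^T\lambda=0$$
for some $\lambda$, which is then unique. Extend $\lambda$ by zeros outside $I$, and define the *signed slack*
$$s(x,c)=b-Ax-\lambda.$$
A settled point with $\lambda_i>0$ for all $i\in I$ satisfies the second-order sufficient conditions, so it is a strict local minimizer.

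**Descent.** *Let $0<\varepsilon\le1$. From any point of $P$ we can reach a settled point with $\lambda\ge-\varepsilon$, without increasing $q$, in $\mathrm{poly}(U,\|c\|)/\varepsilon^2$ operations.*

If $Q$ is not positive definite on $\ker A_I$, move along a direction in $\ker A_I$ with nonpositive curvature and slope until a new constraint is tight. Otherwise, move toward the minimizer on $x+\ker A_I$, stopping if a new constraint becomes tight. After at most $n+1$ such moves the point is settled.

Suppose now that some $\lambda_i<-\varepsilon$. Choose $d$ with $\|d\|\le1/\gamma$, with $A_id=-1$, and with $A_jd=0$ for every other row of slack at most $\gamma$. The slope along $d$ is $\lambda_i$. The step $(\varepsilon\gamma^2/U)d$ is feasible and decreases $q$ by at least $\varepsilon^2\gamma^2/(2U)$. Take this step and repeat.

**Continuity.** *If $x,x'$ are settled for $c,c'$ and $\|x-x'\|\le\gamma$, then*
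$$\|s(x,c)-s(x',c')\|_\infty\le2U^2\big(\|x-x'\|+\|c-c'\|\big).\tag{4}$$

Indeed, all rows in $I(x)\cup I(x')$ have slack at most $\gamma$ at $x$. Hence $\gamma\|\lambda-\lambda'\|\le\|Q(x-x')+c-c'\|$, which gives (4).

**Anticoncentration.** Let $I,S$ be sets of rows such that $A_{I\cup S}$ has independent rows and least singular value at least $\gamma$. Suppose $Q$ is positive definite on $\ker A_I$. The equations $A_Ix=b_I$ and $Qx+c+A_I^T\lambda=0$ then define $s^I(c)=b-Ax-\lambda$ as an affine function of $c$. *If $c$ has independent Gaussian coordinates of standard deviation $r$, then*
$$\mathbb P\big(|s^I_i(c)|\le\beta\text{ for all }i\in S\big)\le(2U^2\beta/r)^{|S|}.\tag{5}$$

To prove this, let $h\in\mathbb R^S$. Choose $d$ with $A_Id=0$, with $A_id=-h_i$ for $i\in S\setminus I$, and with $\|d\|\le\|h\|/\gamma$. Let $\mu\in\mathbb R^I$ equal $-h_i$ on $S\cap I$ and $0$ elsewhere. Changing $c$ by $-Qd-A_I^T\mu$ changes $s^I_S$ by $h$, and this change in $c$ has norm at most $2U^2\|h\|$.

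So every eigenvalue of the covariance of $s^I_S(c)$ is at least $(r/2U^2)^2$. Bounding the Gaussian density gives (5).

### 3.2 The algorithm and its stability

Use the walk $W_t$ of Section 2, with $m=n$, as the linear term. Obtain $x_0$ by descent from the given point. At each time $t\ge1$, take the best of $x_0,\dots,x_{t-1}$ under $W_t$ and apply descent to obtain $x_t$. Thus
$$q(x_t,W_t)\le q(x_{t'},W_t)\quad\text{for all }t'\le t.\tag{6}$$
Arrange $W_T=c$ as in §2.2, and return $x_T$. The parameters $\tau$ and $\varepsilon$ are chosen below.

We analyze the process under $\mathbb P_y$. Put $v_t=\mathbb E\,q(x_t,W_t)$. By (6), $v_t$ is nonincreasing. Since $P$ is bounded, $v_0-v_\tau\le B:=2U^3(1+\|y\|)$.

Fix $\ell\le t\le\tau-\ell$, and put
$$r=\Delta\sqrt\ell,\qquad d=x_t-x_{t-\ell},\qquad \zeta=W_{t+\ell}-W_t,\qquad \Gamma=q(x_{t-\ell},W_t)-q(x_t,W_t)\ge0.$$
At time $t+\ell$, both $x_t$ and $x_{t-\ell}$ are available. So (6) gives
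$$q(x_{t+\ell},W_{t+\ell})\le q(x_t,W_{t+\ell})-(\zeta\cdot d-\Gamma)^+\le q(x_t,W_{t+\ell})-(\zeta\cdot d)^++\Gamma.$$
We have $\mathbb E\Gamma=v_{t-\ell}-v_t$ and $\mathbb E(\zeta\cdot d)^+\ge r\,\mathbb E\|d\|/3$. Therefore
$$r\,\mathbb E\|d\|\le3(v_{t-\ell}-v_{t+\ell}).$$
Average over $t$, using $\ell/\tau=r^2/\rho^2$, to obtain
$$\mathbb E\big[\|x_T-x_{T-\ell}\|\,1_{\ell\le T\le\tau-\ell}\big]\le6Br/\rho^2.\tag{7}$$

### 3.3 Removing degeneracy

Let $J=\lfloor\log_2n\rfloor+2$. We will choose $K=U^{O(1)}$, and then a much larger integer $\Theta=U^{O(1)}$. Put
$$\tau=\Theta^{2J},\qquad \ell_j=\Theta^{2(J-j)},\qquad r_j=\Delta\sqrt{\ell_j}=\rho\Theta^{-j}\quad(1\le j\le J),\qquad\varepsilon=Kr_J.$$
We take $\Theta\ge3$ large enough that $2Kr_1\le\gamma$ and $\theta:=6U^2K/\Theta\le1/16$.

Let $s$ be the signed slack at time $T$. Let $s^{(j)}$ and $I_j$ be the signed slack and the tight set at time $T-\ell_j$. Call the run *stable* if $\ell_1\le T\le\tau-\ell_1$ and
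$$\|s-s^{(j)}\|_\infty\le Kr_j\quad\text{for all }j.$$
Combine (4), (7), the bound $\mathbb E\|W_t-W_{t-\ell_j}\|\le r_j\sqrt n$, and Markov's inequality. They show that the run is unstable with probability at most $2/\Theta^2+U^{O(1)}(1+\|y\|)/K$.

Define the nearly degenerate constraints at scale $j$ by
$$S_j=\{i:|s^{(j)}_i|\le2Kr_j\}.$$
All rows in $I_j\cup S_j$ have slack at most $\gamma$ at $x_{T-\ell_j}$. So they are independent, with least singular value at least $\gamma$. In particular $|S_j|\le n$.

A stable run has the following two properties.

1. *The set $I(x_T)$ agrees with $I_j$ outside $S_j$.* For $i\notin S_j$, the numbers $s_i$ and $s_i^{(j)}$ have the same sign, and both exceed $\varepsilon$ in absolute value. A negative signed slack means that the constraint is tight. A signed slack above $\varepsilon$ means that it is not, because $\lambda\ge-\varepsilon$.
2. *For $i\in S_{j+1}$ we have $|s_i|\le3Kr_{j+1}$, and hence $i\in S_j$.* Both claims follow from the triangle inequality.

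Condition on $T\ge\ell_1$ and on the history up to time $T-\ell_j$. This fixes $I_j$, $S_j$ and $k=|S_j|$. The coordinates of $W_T$ are now independent Gaussians of standard deviation $r_j$.

Suppose the run is stable and $|S_{j+1}|>k/2$. By the two properties, the event in (5) then occurs with $\beta=3Kr_{j+1}$ for one of at most $4^k$ fixed pairs $(I,S)$. Each pair has $I\cup S\subseteq I_j\cup S_j$ and $|S|>k/2$. So this has probability at most
$$4^k\theta^{\lfloor k/2\rfloor+1}\le4\theta.$$

Consequently, except with probability
$$2/\Theta^2+U^{O(1)}(1+\|y\|)/K+4J\theta,$$
the run is stable and $|S_J|\le n2^{1-J}<1$. In that case $|s_i|>\varepsilon$ for every $i$. Since $\lambda\ge-\varepsilon$, every tight constraint has a positive multiplier. So $x_T$ is a certified strict local minimizer.

By Lemma 7, suitable choices of $K$ and $\Theta$ make the algorithm's failure probability at most $\delta/2$. By the Markov and Doob inequalities, $\max_t\|W_t\|\le U^{O(1)}$ except with probability $\delta/2$. The running time is then $\mathrm{poly}(U,\tau,1/\varepsilon)=U^{O(\log n)}$. ∎

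## 4. FLIP with a priority rule: proof of Theorem 4

Represent a cut by $\sigma\in\{\pm1\}^V$. Let $p_v(\sigma)\in\mathbb Z^E$ have entry $\sigma_u$ on each edge $uv$, and zero on edges not incident to $v$. Put $h_v(\sigma)=w\cdot p_v(\sigma)$. Flipping $v$ gains $\sigma_vh_v(\sigma)$.

Write $p_v(t)$ and $h_v(t)$ for the values just before step $t$. In an improving sequence, $h_v$ has opposite signs at consecutive flips of $v$. Any improving sequence has total gain less than $n^2$ and length less than $2^n$.

As in [10, 2], many small gains force many independent linear forms in $w$ to be small. The difficulty is the union bound over sequences. Our observation is that a flip which creates no new linear form can be *predicted*, so it need not be described.

### 4.1 Three lemmas

**Lemma 9.** *Suppose a deterministic procedure learns about $w$ only by adaptively querying values $w\cdot f$ with $f\in\mathbb Z^E$. The probability that its queries have rank at least $r$ and all its answers lie in $[-\beta,\beta]$ is at most $(2\phi\beta)^r$.*

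*Proof.* For fixed independent integer vectors $f_1,\dots,f_r$, the vector $(w\cdot f_i)_i$ has density at most $\phi^r$. To see this, choose a nonsingular $r\times r$ minor and condition on the other coordinates of $w$. The minor has determinant at least $1$ in absolute value.

Dependent queries can be answered from earlier ones, so we may omit them. For each sequence $(f_1,\dots,f_r)$, consider the answer vectors in $[-\beta,\beta]^r$ that lead to these as the first $r$ queries. These sets are disjoint, so their volumes sum to at most $(2\beta)^r$. ∎

**Lemma 10.** *If each subspace $Y_v\subseteq\mathbb R^E$ is supported on the edges at $v$, then $\dim\sum_vY_v\ge\frac12\sum_v\dim Y_v$.*

*Proof.* For each $v$, choose $\dim Y_v$ edges $vu$ that form a coordinate system on $Y_v$. Let the vectors $f_{v,u}\in Y_v$ be the dual basis. Order the vertices so that $v<u$ for at least half of the chosen pairs; any order or its reverse works.

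The vectors $f_{v,u}$ with $v<u$ are independent. Indeed, in a nontrivial combination, take a term $f_{v,u}$ with nonzero coefficient and largest $v$. No other term contributes to the coordinate $vu$. ∎

The next lemma is a variant of a lemma of Goemans; see [19].

**Lemma 11.** *Let $y_1,\dots,y_k\in\{0,\pm1\}^E$ lie in a subspace of dimension at most $d$, where $1\le d\le n$. If $0<|w\cdot y_{i+1}|\le|w\cdot y_i|/(5n)$ for all $i<k$, then $k<2d$.*

*Proof.* Suppose $k\ge2d$, and put $B=5n$. Consider the $B^{2d}$ sums $\sum_{i\le2d}\alpha_iy_i$ with $\alpha_i\in\{0,\dots,B-1\}$. They have distinct inner products with $w$, because the first differing term outweighs all later terms together.

Each sum is determined by at most $d$ fixed coordinates, and each coordinate takes at most $4dB$ values. Hence $B^{2d}\le(4dB)^d$, which contradicts $B>4d$. ∎

### 4.2 Slow blocks are unlikely

Let $L$ be the power of two with $n^2\le L<2n^2$. Fix the seed and a block of $L$ consecutive step numbers. Call the block *slow* if FLIP performs all its steps and each gains at most $\varepsilon$. We prove that
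$$\mathbb P(\text{the block is slow})\le n^{O(1)}\phi\varepsilon.\tag{8}$$

We may assume that $|h_v(\sigma)|>\varepsilon2^{-n}$ for all $\sigma$ and all non-isolated $v$. By a union bound, this fails with probability at most $2n\phi\varepsilon$.

**Choosing an interval.** The block contains an interval $I$ in which at least a third of the flipped vertices are flipped more than once.

Suppose not, and let $\nu(I)$ count the distinct vertices flipped in $I$. Every dyadic interval $I$ with halves $I',I''$ then satisfies $\nu(I')+\nu(I'')\le\frac43\nu(I)$. So the block involves at least $(3/2)^{\log_2L}>\sqrt L\ge n$ vertices, which is impossible.

**Fresh steps.** For a vertex $v$ flipped in $I$, let $t_v$ be its first flip in $I$, and put $d_v(t)=p_v(t)-p_v(t_v)$. Call $v$ *visible* at a step $t>t_v$ if $d_v(t)$ lies in the span of the vectors $d_v(t')$ at its earlier flips $t'\in I$.

A step that flips $v$ is *initial* if it is $t_v$, *old* if $v$ is visible, and *fresh* otherwise.

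Let $D_v$ count the fresh steps of $v$, and put $D=\sum_vD_v$. The second flip of a vertex is always fresh, because $h_v$ has changed sign. Thus $D\ge1$ and $\nu(I)\le3D$. By Lemma 10, the vectors $d_v(t)$ at fresh steps have rank at least $D/2$. In a slow block, each of them satisfies $|w\cdot d_v(t)|\le2\varepsilon$.

**A decoder.** We describe a procedure that replays $I$ from a short message. It knows $G$, $\varepsilon$, the seed and the block. The message lists:

- the endpoints of $I$;
- the time, the vertex $v$ and the sign $\sigma_v$ of each initial or fresh step;
- some *hints*, defined below.

Having replayed the steps of $I$ before $t$, the decoder knows $\sigma_v$ and $d_v(t)$ for every vertex $v$ already flipped. So it knows which vertices are visible. It queries $w\cdot d_v(t)$ at fresh steps, and makes no other queries. By linearity, for every visible $v$ it knows
$$w\cdot d_v(t)=h_v(t)-h_v(t_v).$$

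It also needs the sign of $h_v(t)$. A hint is a triple $(t,v,\hat h)$ with
$$|\hat h-h_v(t)|\le|h_v(t)|/(5n).$$
When $\varepsilon2^{-n}<|h_v(t)|\le\varepsilon$, we can choose $\hat h$ among the $O(n^2)$ numbers $\pm\varepsilon(1+\frac1{5n})^{-j}$ with $0\le j\le5n^2$. From the latest hint $(t',v,\hat h)$, the decoder estimates $h_v(t)$ by
$$\hat h+w\cdot\big(d_v(t)-d_v(t')\big).$$

We give a hint for $v$ at $t_v$. We give another at each step $t$ at which $v$ is visible and the estimate would otherwise be zero or have the wrong sign. At such a step, $|h_v(t)|$ is at most the estimation error, so
$$|h_v(t)|\le|h_v(t')|/(5n)\le\varepsilon.$$
The vectors $p_v(t)$ at hint times lie in a space of dimension at most $D_v+1\le n$. By Lemma 11, $v$ receives fewer than $2(D_v+1)$ hints. There are therefore at most $8D$ hints in total.

The decoder now knows which visible vertices are improving. By the definition of a priority rule, it also knows their relative order. At an old step, the flipped vertex is visible and is first among all improving vertices. It is therefore first among the visible improving vertices, and the decoder identifies it. So the replay is correct.

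**The union bound.** Besides the endpoints, a message has at most $12D$ items, each with $n^{O(1)}$ possible values. For each $D$ there are thus at most $n^{CD}$ messages, where $C$ is an absolute constant.

For a fixed message, the decoder is a procedure as in Lemma 9; we let it halt if it ever cannot continue. Hence
$$\mathbb P(\text{the block is slow})\le2n\phi\varepsilon+\sum_{D\ge1}n^{CD}(4\phi\varepsilon)^{\lceil D/2\rceil}.$$
If $4\phi\varepsilon n^{2C}\le\frac12$, this is at most $n^{O(1)}\phi\varepsilon$. Otherwise (8) is trivial.

### 4.3 The running time

Suppose FLIP takes at least $2KL$ steps, and put $\varepsilon=n^2/K$. Fewer than $K$ steps gain more than $\varepsilon$. So at least $K$ of the first $2K$ disjoint blocks are slow. By (8) and Markov's inequality, this has probability at most $n^{O(1)}\phi/K$. Summing over $K\le2^n$ proves Theorem 4. ∎

## 5. Arbitrary pivot rules: proof of Theorem 5

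Now let $L$ be the power of two with $6n\le L<12n$. Record a sequence of $L$ flips as a string over $V\times\{\pm1\}$, listing each flipped vertex and its sign before the flip.

An *arc* of $v$ is a pair $s<t$ of consecutive occurrences of $v$. Its *vector* has, on each edge $uv$, the entry $-2$ times the sum of the recorded signs of $u$ between $s$ and $t$. Its other entries are zero. For an actual sequence of flips, this vector is $p_v(t)-p_v(s)$. An arc with vector $f$ is *small* if $|w\cdot f|\le2\varepsilon$.

Call a sequence *slow* if every flip has gain in $(0,\varepsilon]$. Then all its arcs are small and have nonzero vectors.

Earlier proofs use the arcs of one length scale. We use arcs of all lengths together, by counting sequences along a binary tree.

### 5.1 A random tree

Order the $L-1$ gaps between consecutive steps linearly. Recursively splitting each interval at its highest gap gives a binary tree whose leaves are the steps.

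The *height* of an arc is its highest gap. An arc is a *valley* if it is lower than each adjacent arc of the same vertex. The smallest tree interval containing a valley of $v$ contains no other occurrence of $v$.

**Lemma 12.** *There is a distribution on orders under which every string of length $L$ has $\Omega(L/\log\log L)$ valleys in expectation.*

*Proof.* The *level* of gap $i$ is the exponent of $2$ in $i$. The level of an arc is the largest level of its gaps. Adjacent arcs of a vertex have different levels, because any interval of positive integers has a unique element of largest level.

Choose $j$ uniformly from $\{0,\dots,\lceil\log_2\log_2L\rceil\}$, and put $b=2^j$. Partition the levels into bands of $b$ consecutive levels, with a uniformly random offset. Order the gaps first by band. Within each band, order them from left to right or from right to left, according to an independent fair coin.

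Consider three consecutive arcs of a vertex, with levels $\lambda_1,\lambda_2,\lambda_3$. If these levels are not monotone, then $b=1$ makes the middle arc a local extremum of height.

Otherwise put $d=|\lambda_3-\lambda_1|$, and consider the value of $b$ with $d\le b<2d$. With probability $d/b>\frac12$, exactly one band boundary separates $\lambda_1$ from $\lambda_3$. The middle arc then shares a band with exactly one neighbor. Its comparison with that neighbor is decided by a fair coin, and its comparison with the other neighbor is fixed. So it is a local extremum with conditional probability $\frac12$.

In both cases the middle arc is a local extremum with probability $\Omega(1/\log\log L)$. There are at least $L-3n\ge L/2$ middle arcs. Each local maximum is followed by a valley before the next local maximum. So the number of valleys is at least half the number of these extrema. ∎

Independently choose a uniformly random set $O\subseteq V$. Call an arc of $v$ *usable* if $v\in O$ and its vector is nonzero on some edge $uv$ with $u\notin O$. Each arc with a nonzero vector is usable with probability at least $1/4$.

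Thus, for some $c_0=\Omega(L/\log\log L)$, every slow sequence has at least $2c_0$ usable valleys in expectation. It never has more than $L$. So it has at least $c_0$ with probability at least $c_0/L$.

### 5.2 Counting along the tree

**Lemma 13.** *Fix the order and $O$, and put $\pi=4\phi\varepsilon$. The probability that some slow sequence has at least $c_0$ usable valleys is at most*
$$2n^2L^2(4n)^{L/c_0}\pi+e2^{-L}.$$

*Proof.* Define $\nu$ and $\theta$ by $\pi\nu=(4n)^{-L/c_0}$ and $\nu=nL\theta$. The first term of the bound equals $2nL/\theta$, so we may assume $\theta\ge n$.

Condition on all weights except those between $O$ and $V\setminus O$. For $v\in O$, let $\omega_v$ consist of the remaining weights at $v$. The variables $\omega_v$ are independent. Whether a usable arc of $v$ is small depends only on $\omega_v$, and this event has probability at most $\pi$.

For a string $x$, let $S(x)$ be the set of vertices with a usable arc in $x$. For each tree interval $I$ and each string $x$ on $I$, we define a weight $\mu_I(x,\omega)\ge0$ that depends only on $\omega_{S(x)}$. Put
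$$Z_I=\sum_x\mu_I(x,\omega).$$
For $S\subseteq O$, call $(I,S)$ *good* if
$$\mathbb E[Z_I\mid\omega_S]\le\theta^{|S|}\,\mathbb EZ_I.$$
This condition depends only on $\omega_S$, and it always holds when $S=\emptyset$. Controlling all such conditional expectations is in the spirit of Kim and Vu [15].

At a leaf, every letter has weight $1/(2n)$, so $Z_I=1$. Now let $I$ have children $I',I''$, and write $x=x'x''$. Put
$$S=S(x')\cap S(x''),\qquad R=S(x)\setminus\big(S(x')\cup S(x'')\big).$$
Define
$$\mu_I(x)=\mu_{I'}(x')\,\mu_{I''}(x'')\cdot\nu^{-|S|}\,1_{(I'',S)\text{ good}}\cdot\prod_{v\in R}\frac{1_{\text{the first usable arc of }v\text{ in }x\text{ is small}}}{\pi}.$$

The last product has mean at most $1$ and is independent of the other factors. Given $\omega_S$, the first two factors are independent. Summing over $x'$ and $x''$ therefore gives
$$\mathbb EZ_I\le\sum_S\nu^{-|S|}\,\mathbb E\Big[1_{(I'',S)\text{ good}}\;\mathbb E[Z_{I'}\mid\omega_S]\;\mathbb E[Z_{I''}\mid\omega_S]\Big]\le\Big(1+\frac\theta\nu\Big)^n\,\mathbb EZ_{I'}\,\mathbb EZ_{I''}.$$
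We have $(1+\theta/\nu)^n\le e^{1/L}$, and the tree has $L-1$ internal nodes. Hence $\mathbb EZ_{\rm root}\le e$.

By Markov's inequality, the probability that some pair $(I'',S)$ is not good is at most
$$L\big((1+1/\theta)^n-1\big)\le2nL/\theta.$$

Suppose all these pairs are good, and let $x$ be a slow sequence with at least $c_0$ usable valleys. All the indicators in its weight equal $1$. Let $c$ be the sum of $|R|$ over the tree. Each usable valley contributes one to this sum, so $c\ge c_0$.

Telescoping the identity $|S(x)|=|S(x')|+|S(x'')|-|S|+|R|$ shows that the sum of $|S|$ over the tree is at most $c$. Therefore
$$Z_{\rm root}\ge(2n)^{-L}(\pi\nu)^{-c}\ge2^L.$$
By Markov's inequality, this has probability at most $e2^{-L}$. ∎

Average Lemma 13 over the order and $O$. By the end of §5.1, the probability that any slow sequence of length $L$ exists is at most $L/c_0$ times the bound of the lemma. This is
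$$\phi\varepsilon\,n^{O(\log\log n)}+O(L2^{-L}).$$

An improving sequence of length $KL$ contains a slow block of length $L$ for $\varepsilon=n^2/K$. Summing over $K\le2^n$, and using $L\ge6n$, proves Theorem 5. ∎
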